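\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\renewcommand{\c}{{\mathbb C}}
\renewcommand{\o}{{\mathcal O}}
\renewcommand{\a}{{\mathbb A}}
\renewcommand{\r}{{\mathbb R}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Exotic spheres as links of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Exotic spheres entered algebraic geometry with \cite{briesk}: every homotopy sphere of dimension $2n-1\geq 5$ that bounds a parallelizable manifold is the link of a weighted homogeneous hypersurface singularity. Such a link is a Seifert bundle over a projective orbifold. This point of view was developed in \cite{or-wa} and, over arbitrary fields, in \cite{kol}. It led to Sasaki--Einstein metrics on these spheres \cite{bgk, lst}.

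The remaining homotopy spheres are called \emph{very exotic}. It is not known whether any of them is the link of an isolated complex singularity. For weighted homogeneous singularities this is the question whether a very exotic sphere can be Sasakian; see \cite[Chap.~9]{bg-book}.

\begin{defn}\label{sing.defn}
Let $K\subset \c$ be a field. A \emph{singularity over $K$} of dimension $n$ is an affine $K$-scheme $X$ of finite type and pure dimension $n$, with a point $x\in X(K)$ such that $X\setminus\{x\}$ is smooth. Its \emph{link} $L$ is the intersection of $X(\c)$ with a small sphere around $x$, with the boundary orientation. We always assume that $n\geq 3$.
\end{defn}

The earlier restrictions on $L$ rely on a filling, on a metric or on a free action. If $X$ is a complete intersection, then $L$ bounds the parallelizable Milnor fiber. If $X$ is smoothable, then $L$ is Stein fillable. By work of Wall, Schultz, Stolz and Burklund--Hahn--Senger, completed in \cite{bu-se}, a Stein fillable homotopy sphere bounds a parallelizable manifold, except for one class in dimension $23$. The \emph{Hitchin spheres}, those with nonzero $\alpha$-invariant, carry no metric of positive scalar curvature \cite{hitchin} and no free circle action \cite{lee}. On the other hand, infinitely many very exotic spheres do have free circle actions \cite{ba-qu}.

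This paper gives three obstructions which need neither a smoothing nor a group action. Assume that $L$ is a homotopy sphere.
\begin{itemize}
\item Galois conjugation multiplies the class of $L$ in the cokernel of the $J$-homomorphism by a power of the cyclotomic character (\ref{galois.thm}). So the differentiable structure of $L$ forces roots of unity into the field of definition, and for every number field there are infinitely many exotic spheres that are not links over it (\ref{toda.exmp}).
\item If $X$ is defined over $\r$, then $L$ is not a Hitchin sphere (\ref{real.thm}).
\item If $X$ is Cohen--Macaulay, then $L$ is not a Hitchin sphere (\ref{cm.thm}).
\end{itemize}

These results fall short of settling the question over $\c$. We construct no very exotic link, and no single sphere is excluded for all complex singularities.

Section 1 describes the class of a link in terms of morphisms of schemes. The Galois action is computed in section 2. The method is Sullivan's Galois symmetry of completed homotopy types \cite{sul}, as used for the Adams conjecture. Real singularities are treated in section 3 and Cohen--Macaulay singularities in section 4. The latter adapts the deformation argument for theta characteristics of \cite{atiyah, mumford} to a family with a singular total space.

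\section{The framed class of a link}

\begin{notation}
Let $\Theta_{2n-1}$ be the group of oriented homotopy spheres of dimension $2n-1$, and $\pi^s_{2n-1}$ the stable stem. A framing $\phi$ of the stable normal bundle of $\Sigma\in\Theta_{2n-1}$ gives a class $[\Sigma,\phi]\in\pi^s_{2n-1}$. Its image
$$
\rho(\Sigma)\in \coker J_{2n-1}
$$
does not depend on $\phi$. By \cite{ke-mi}, $\rho$ is a surjective homomorphism, and its kernel consists of the spheres that bound parallelizable manifolds.

If the link $L$ of $x\in X$ is a homotopy sphere, we set $\rho(X):=\rho(L)$.
\end{notation}

\begin{say}[Schemes attached to a singularity]\label{schemes.say}
Let $x\in X$ be a singularity over $\c$ whose link $L$ is a homotopy sphere. Embed $X\subset \a^N$ with $x=0$ and codimension $c:=N-n\geq n$. Set
$$
Y:=X\setminus\{0\}\subset P:=\a^N\setminus\{0\}.
$$
Let $V\to Y$ be the normal bundle and $F\to Y$ its bundle of frames. Let $D\to\a^1$ be the deformation to the normal bundle. That is, blow up $Y\times\{0\}$ in $P\times \a^1$ and remove the birational transform of $P\times\{0\}$. It contains $Y\times \a^1$, and its fibers over $0$ and $1$ are $V$ and $P$. We obtain morphisms of pairs of schemes over $\a^N$
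$$
\bigl(F\times \a^c,\,F\times(\a^c\setminus\{0\})\bigr)\to (V,V\setminus Y)\to \bigl(D,D\setminus(Y\times\a^1)\bigr)\leftarrow (P,P\setminus Y).
\eqno{(\ref{schemes.say}.1)}
$$

For a scheme $Z$ of finite type over $\a^N$, let $Z_\epsilon\subset Z(\c)$ be the preimage of the open ball of radius $\epsilon$. For small $\epsilon$ its homotopy type is finite and independent of $\epsilon$. Thus $Y_\epsilon\simeq L$ and $P_\epsilon\simeq S^{2N-1}$. Since $\pi_{2n-2}U(c)=0$, the normal bundle is topologically trivial, and $F_\epsilon\simeq L\times U(c)$.

All the spaces $Z_\epsilon$ in the last three pairs are simply connected. For $D_\epsilon$, note that $D_\epsilon\setminus V_\epsilon=P_\epsilon\times\c^*$, whose fundamental group is generated by a loop around the divisor $V_\epsilon$. The other cases are clear since $c\geq 2$.

The last two arrows in (\ref{schemes.say}.1) induce equivalences on the cofibers of the pairs. Their composite is the usual identification, given by a tubular neighborhood, of $P_\epsilon/(P\setminus Y)_\epsilon$ with the Thom space of $V$. Let $T$ be the suspension spectrum of this cofiber. Let $W\simeq S^{2c}$ be the suspension spectrum of $\c^c/(\c^c\setminus\{0\})$. We get stable maps
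$$
(P_\epsilon)_+\to T\leftarrow (F_\epsilon)_+\wedge W,
$$
and hence three homomorphisms
$$
\begin{array}{rccl}
\kappa:&\pi_{2N-1}(P_\epsilon)&\to&\pi_{2N-1}(T),\\
\theta:&\pi_{2n-1}(F_\epsilon)\otimes\pi_{2c}(W)&\to&\pi_{2N-1}(T),\\
\iota:&\pi^s_{2n-1}\otimes\pi_{2c}(W)&\to&\pi_{2N-1}(T).
\end{array}
$$
Here $\iota$ is induced by any point of $F_\epsilon$. No base points are needed, since $P_\epsilon$ and $F_\epsilon$ are connected simple spaces.

The complex orientations give generators $e\in\pi_{2N-1}(P_\epsilon)$ and $w\in \pi_{2c}(W)$.
\end{say}

The next lemma recovers $\rho(X)$ from these maps without choosing a framing. This matters because the framings need not be algebraic.

\begin{lem}\label{linear.lem}
Notation as above.
\begin{enumerate}
\item Every element of $\pi_{2N-1}(T)$ can be written uniquely as $m\,\kappa(e)-\iota(\beta\otimes w)$ with $m\in\z$ and $\beta\in\pi^s_{2n-1}$.
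\item If this element equals $\theta(s\otimes w)$ for some $s$, then the image of $\beta$ in $\coker J_{2n-1}$ is $m\,\rho(X)$.
\item There is an $s$ for which $m=1$.
\end{enumerate}
\end{lem}

Proof. A section $\phi:L\to F_\epsilon$ is a framing of the normal bundle of $L\subset S^{2N-1}$. We also view it as an element of $\pi_{2n-1}(F_\epsilon)$. It gives an equivalence
$$
T\simeq L_+\wedge W\simeq W\vee (L\wedge W).
$$
On $\pi_{2N-1}$, the first summand is the image of the injective map $\iota$. The second summand is infinite cyclic, generated by $\theta(\phi\otimes w)$.

The class $\kappa(e)$ is the Pontryagin--Thom collapse. It has degree $1$ on the top cell, and its projection to $W$ is the framed cobordism class of $(L,\phi)$. Therefore
$$
\theta(\phi\otimes w)=\kappa(e)-\iota([L,\phi]\otimes w).
$$
This proves (1) and (3), and it proves (2) when $s$ is the class of a section. These classes generate $\pi_{2n-1}(F_\epsilon)\cong\z\oplus\pi_{2n-1}U(c)$, and (2) is additive in $s$.\qed

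\section{Galois conjugation}

\begin{notation}
For $\sigma\in\aut(\c)$, let $X^\sigma\subset\a^N$ be obtained by applying $\sigma$ to the coefficients of the equations of $X$. The \emph{cyclotomic character} $\chi:\aut(\c)\to\hat\z^*$ is defined by $\sigma(\zeta)=\zeta^{\chi(\sigma)}$ for all roots of unity $\zeta$. The group $\hat\z^*$ acts on every finite abelian group by multiplication.
\end{notation}

\begin{say}[Completed homotopy types]\label{etale.say}
Fix a prime $p$. We use the following standard facts; see \cite{ar-ma, fri, bo-ka, sul}.

(1) A noetherian scheme $Z$ has a functorial \'etale topological type. Its Bousfield--Kan $\f_p$-completion, followed by the homotopy limit, gives a space $\hat Z$. This is functorial for all morphisms of schemes, not only for those over $\c$. A map of the underlying pro-spaces that is an isomorphism on $\f_p$-cohomology induces an equivalence of the completions. If $Z$ is of finite type over $\c$, then $\hat Z$ is the $p$-completion of $Z(\c)$.

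(2) For $Z$ of finite type over $\a^N$, let $Z^h$ be its base change to the henselization of $\a^N$ at $0$. Then $\widehat{Z^h}$ is naturally the $p$-completion of $Z_\epsilon$.

Indeed, each pointed \'etale neighborhood of $0$ has a unique pointed analytic section over a small ball. These sections give a natural map from the system of the $Z_\epsilon$ to the \'etale type of $Z^h$. On $\f_p$-cohomology it is the map from the \'etale to the analytic stalk at $0$ of the higher direct images of $\f_p$ under $Z\to\a^N$. This is an isomorphism by the comparison theorem \cite[XVI.4.1]{sga4}.

(3) For a simple space of finite type, $p$-completion tensors the homotopy groups with $\z_p$. It does not change the $p$-completed suspension spectrum, and it commutes with finite products of such spaces.

(4) The coordinatewise action of $\sigma$ on $\c^m$ comes from an automorphism of the scheme $\a^m_\c$. The induced self-map of the completion of $\a^m\setminus\{0\}$, which is a $p$-complete $(2m-1)$-sphere, has degree $\chi(\sigma)^m$. This restates that $H_{2m-1}(\a^m\setminus\{0\},\z_p)=\z_p(m)$.
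\end{say}

\begin{thm}\label{galois.thm}
Let $x\in X$ be an $n$-dimensional singularity over $\c$ and $\sigma\in\aut(\c)$. Assume that the links of $X$ and of $X^\sigma$ are homotopy spheres. Then
$$
\rho(X^\sigma)=\chi(\sigma)^{-n}\rho(X).
$$
\end{thm}

Proof. It is enough to prove this for the $p$-primary parts, one prime at a time. Write $\chi\in\z_p^*$ for the $p$-adic component of $\chi(\sigma)$.

Base change (\ref{schemes.say}.1) to the henselization at $0$ and apply (\ref{etale.say}.1). Take cofibers and pass to $p$-completed suspension spectra. By (\ref{etale.say}.2--3) we obtain the $p$-completions of the spectra and maps in (\ref{schemes.say}). The identification of the first cofiber with $F_+\wedge W$ is induced by the two projections of $F\times \a^c$, and these are again morphisms of schemes.

Thus the maps $\kappa,\theta,\iota$, tensored with $\z_p$, are determined functorially by a diagram of schemes. Since (\ref{linear.lem}) is a statement about homomorphisms of finitely generated abelian groups, it remains true after tensoring with $\z_p$.

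Denote the corresponding objects for $X^\sigma$ by primes. The automorphism of $\a^N_\c$ given by $\sigma$ fixes $0$ and carries $X$ to $X^\sigma$. It induces an isomorphism $g$ from the whole diagram for $X$ to the diagram for $X^\sigma$. So $g$ carries $\kappa,\theta,\iota$ to $\kappa',\theta',\iota'$. By (\ref{etale.say}.4),
$$
g_*e=\chi^Ne'\quad\mbox{and}\quad g_*w=\chi^cw'.
$$

By (\ref{linear.lem}.2--3) there are $s$ and a representative $\beta$ of $\rho(X)$ such that
$$
\theta(s\otimes w)=\kappa(e)-\iota(\beta\otimes w).
$$
Applying $g$ and dividing by $\chi^c$, we get
$$
\theta'(g_*s\otimes w')=\chi^{n}\kappa'(e')-\iota'(\beta\otimes w').
$$
Now (\ref{linear.lem}.2) for $X^\sigma$ shows that $\beta$ represents $\chi^n\rho(X^\sigma)$.\qed

\medskip
When $\sigma$ is complex conjugation, this is the elementary fact that conjugation multiplies the orientation of the link by $(-1)^n$. The other $\sigma$ are discontinuous and induce no map between the links.

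\begin{cor}\label{field.cor}
Let $x\in X$ be an $n$-dimensional singularity over $K\subset\c$ whose link is a homotopy sphere. Let $m$ be the order of $\rho(X)$. Then the exponent of the group $\operatorname{Gal}(K(\mu_m)/K)$ divides $n$.

In particular, for $K=\q$ the order $m$ divides $2$ if $n$ is odd, and it divides the denominator of $B_n/2n$ if $n$ is even, where $B_n$ is the Bernoulli number.
\end{cor}

Proof. Every element of this Galois group extends to some $\sigma\in\aut(\c)$ that fixes $K$. Then $X^\sigma=X$, so $\chi(\sigma)^n\equiv1 \bmod m$ by (\ref{galois.thm}). The last assertion is the classical value of the largest $m$ such that $u^n\equiv 1\bmod m$ for every $u$ prime to $m$.\qed

\begin{exmp}\label{toda.exmp}
For an odd prime $p$, the $p$-primary image of $J$ lies in degrees congruent to $-1$ modulo $2p-2$. The following elements are nonzero of order $p$ \cite{rav, mrw}, and their degrees are not of this form. So each of them is $\rho(\Sigma)$ for some very exotic sphere $\Sigma$.

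(1) Let $\rho(\Sigma)=\alpha_1\beta_1$, so $\dim\Sigma=2p^2-5$. Here $n=p^2-2\equiv-1\bmod(p-1)$. If $\Sigma$ is the link of a singularity over $K$, then $K$ contains the $p$th roots of unity.

(2) Let $p\geq5$ and $\rho(\Sigma)=\alpha_1\beta_1^2$. Here $n=2p^2-p-3\equiv-2\bmod (p-1)$, so $K$ has to contain $\cos(2\pi/p)$. For instance, there is an exotic $83$-sphere that can be a link only over fields containing $\sqrt5$. Since $n$ is even, complex conjugation gives no information in these cases.

(3) Let $p\geq7$ and $\rho(\Sigma)=\gamma_t$ with $t\geq1$, so
$$
\dim\Sigma=2(p^3-1)t-2(p^2-1)-2(p-1)-3.
$$
Again $n\equiv-1\bmod(p-1)$, and $K$ has to contain the $p$th roots of unity.

A number field contains only finitely many roots of unity. Hence, for every number field $K$, there is an arithmetic progression of dimensions each of which has an exotic sphere that is not the link of any singularity over $K$.
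\end{exmp}

\begin{cor}\label{q.cor}
Let $x\in X$ be an $n$-dimensional singularity over $\q$ whose link is a homotopy sphere. If an odd prime $p$ divides the order of $\rho(X)$, then
$$
(p-1)\mid n\quad\mbox{and}\quad n\geq p(p-1)^2.
$$
\end{cor}

Proof. The divisibility follows from (\ref{field.cor}).

For the inequality we use three properties of the $p$-primary Adams--Novikov spectral sequence \cite[Chaps.~4--5]{rav}. The group $E_2^{s,t}$ vanishes unless $2p-2$ divides $t$. The image of $J$ maps isomorphically to the line $s=1$. For odd $s$, the group $E_2^{s,t}$ vanishes if $t<2p-2+p(p-1)(s-1)$.

Thus the $p$-part of $\rho(X)$ has a representative detected in some $E_2^{s,t}$ with $s>1$ and $t=2n-1+s$. Since $p-1$ divides $n$, we have $s\equiv1\bmod(2p-2)$, hence $s\geq 2p-1$. The vanishing line gives $2n-1\geq 2p(p-1)^2-1$.\qed

\begin{rem}[Seifert bundles]\label{seifert.rem}
Let $Y\to Z$ be a Seifert $G_m$-bundle over a projective variety, with smooth total space and ample Chern class. By \cite{kol}, $Y$ is the complement of the vertex in a weighted homogeneous singularity. The link is the associated Seifert circle bundle. Its diffeomorphism type is constant in connected smooth families of such bundles, by Ehresmann's theorem.

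So (\ref{field.cor}) applies to every member of a connected family that has a member defined over $K$. For example, fix a graded $\q$-algebra, such as a weighted homogeneous coordinate ring of a flag variety, and fix a list of degrees. The equations of these degrees that cut out a complete intersection which is smooth outside the vertex form an open subset, defined over $\q$, of an affine space. If this set is not empty, it is connected and has a $\q$-point. Thus (\ref{field.cor}) for $K=\q$, (\ref{q.cor}) and (\ref{real.thm}) hold for all of these complete intersections, whatever their coefficients.
\end{rem}

\section{Real singularities}

\begin{say}[The $\alpha$-invariant]\label{alpha.say}
Let $M$ be a closed spin manifold of dimension $8k+1$. It has a real spinor bundle $S$ on which tangent vectors act by symmetric operators $c(v)$ with $c(v)^2=|v|^2$. The Dirac operator $\mathcal D=\sum c(e_i)\nabla_{e_i}$ is real and skew-adjoint, and
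$$
\alpha(M):=\dim_\r\ker \mathcal D \bmod 2
$$
is a spin cobordism invariant. It equals the push forward of $1$ in $KO$-theory \cite{as5}.

For every $k\geq1$, the homomorphism $\alpha:\Theta_{8k+1}\to\z/2$ is onto; see \cite{hitchin}. So half of the homotopy spheres of this dimension are Hitchin spheres. The corresponding singularities would have dimension $n=4k+1$.
\end{say}

\begin{thm}\label{real.thm}
Let $x\in X$ be a singularity over $\r$ of dimension $4k+1$ whose link $L$ is an integral homology sphere. Then $\alpha(L)=0$.
\end{thm}

Proof. Using a real embedding of $X$, complex conjugation restricts to an isometric involution $\tau$ of $L$. It reverses the orientation since $\dim X$ is odd.

The fixed set $R$ of $\tau$ is the link of $X(\r)$. By Smith theory, $R$ is either empty or a $\z/2$-homology sphere of dimension $4k$. In particular it is orientable. Its normal bundle in $L$ is $TR\oplus\r$, because the normal bundle of the real locus of a complex manifold is isomorphic to its tangent bundle. The rational Pontryagin classes $p_i(R)$ vanish for $i<k$ since their cohomology groups do. Then $p_k(R)=0$ by the signature theorem. Hence
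$$
\mbox{$R$ and its normal bundle have trivial rational Pontryagin classes.}
\eqno{(\ref{real.thm}.1)}
$$

As $\dim L$ is odd, $-d\tau$ preserves the orientation of frames. The spin structure of $L$ is unique, so $-d\tau$ lifts to an orthogonal automorphism $\tilde\tau$ of $S$ covering $\tau$. It satisfies $\tilde\tau\mathcal D=-\mathcal D\tilde\tau$ and $\tilde\tau^2=\pm1$. In particular $\tilde\tau$ acts on $\ker\mathcal D$.

If $\tilde\tau^2=-1$, then $\ker\mathcal D$ is a complex vector space and we are done. If $\tilde\tau^2=1$, then $\dim\ker\mathcal D$ has the same parity as $\tr(\tilde\tau|\ker\mathcal D)$. We show that this trace is zero.

Consider $L\times S^1$, with the periodic spin structure on $S^1$. Both of its complex half spinor bundles are the pull back of $S\otimes\c$, and its Dirac operator is $\mathcal D^+=\partial_\vartheta+i\mathcal D$. The kernel and the cokernel of $\mathcal D^+$ are both $\ker\mathcal D\otimes\c$.

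The involution $h(y,\vartheta):=(\tau y,-\vartheta)$ preserves the orientation. Let $\tilde h$ be its lift given by $\tilde\tau$. Then $\tilde h$ anticommutes with $\mathcal D^+$. So the pair $(\tilde h,-\tilde h)$ acts on the two half spinor bundles and commutes with $\mathcal D^+$. It is compatible with Clifford multiplication, hence it is a scalar multiple of a spin lift of $h$. Its equivariant index is
$$
2\tr(\tilde\tau|\ker\mathcal D).
$$

The fixed set of $h$ consists of two copies of $R$. By the fixed point formula for involutions \cite{as3, at-hi}, each of them contributes a constant multiple of
$$
\int_R\hat A(R)\prod_j\frac1{\cosh(y_j/2)},
$$
where the $y_j$ are the Pontryagin roots of the normal bundle. This vanishes by (\ref{real.thm}.1), since $\dim R>0$.\qed

\begin{cor}
In dimensions at most $13$, there is only one nonzero value of $\rho$ that the link of a singularity over $\r$ can possibly have. It is the class of the very exotic $9$-spheres that bound spin manifolds.
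\end{cor}

Proof. The group $\coker J_{m}$ is zero for $m=5,7,11$. It is $\z/3$ for $m=13$, and this is excluded by (\ref{field.cor}). It is $(\z/2)^2$ for $m=9$, and two of the three nonzero classes are excluded by (\ref{real.thm}).\qed

\section{Cohen--Macaulay singularities}

The following result is suggested by the relation between Gorenstein algebras and hermitian $K$-theory found in \cite{hjny}. Our proof does not use motivic methods. We put the singularity in a family over a disc and read off $\alpha$ from the monodromy of Serre duality.

\begin{thm}\label{cm.thm}
Let $x\in X$ be a Cohen--Macaulay singularity over $\c$ of dimension $4k+1$ whose link $L$ is an integral homology sphere. Then $\alpha(L)=0$.

In particular, no Hitchin sphere is the link of a rational singularity.
\end{thm}

We start with the construction of the family.

\begin{lem}\label{family.lem}
Under the assumptions of (\ref{cm.thm}), there are a flat projective morphism $f:\mathcal X\to\Delta$ to a disc, a point $x'\in f^{-1}(0)$ and a line bundle $\vartheta$ on $\mathcal X$ such that
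\begin{enumerate}
\item the analytic germs $(x'\in\mathcal X)$ and $(x\in X)$ are isomorphic,
\item $f$ is smooth outside $x'$, and
\item $\mathcal X$ is Gorenstein and $\vartheta^{2}\cong\omega_{\mathcal X/\Delta}$.
\end{enumerate}
\end{lem}

Proof. An isolated Cohen--Macaulay singularity of dimension at least $2$ is normal, so we may assume that $X$ is irreducible. Since the depth is at least $3$, we have $H^1(Y_\epsilon,\o)=0$. Also $H^2(Y_\epsilon,\z)=0$. By the exponential sequence, every holomorphic line bundle on $Y_\epsilon$ is trivial. The sheaf $\omega_X$ is reflexive, hence it is free at $x$ and $X$ is Gorenstein.

Choose a projective compactification $\bar X$ that is smooth outside $x$, and write $\omega:=\omega_{\bar X}$. Let $A$ be a line bundle such that $(\omega\otimes A^2)^2$ is very ample. A general section of the latter defines a double cover $g:X'\to\bar X$ that is \'etale over $x$. Then
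$$
\omega_{X'}\cong g^*(\omega\otimes A)^2.
$$
The variety $X'$ is smooth outside the two preimages $x',x''$ of $x$.

Let $H$ be very ample on $X'$. Let $s_0$ be general among the sections of $H^2$ that vanish at $x'$, and let $s_1$ be a general section of $H^2$. By Bertini's theorem, $(s_0=0)$ is smooth outside $x'$ and does not contain $x''$. Furthermore $s_1(x')\neq0$. Set
$$
\mathcal X:=(s_0=ts_1)\subset X'\times\Delta,
$$
where $t$ is the coordinate on $\Delta$.

Near $x'$ this is the graph of $s_0/s_1$, which gives (1). The central fiber is smooth outside $x'$, so $f$ has only finitely many singular fibers over a smaller disc, and we get (2) after shrinking $\Delta$. By adjunction, (3) holds with $\vartheta$ the pull back of $g^*(\omega\otimes A)\otimes H$.\qed

\begin{say}[Proof of (\ref{cm.thm})]
Take $f:\mathcal X\to\Delta$ and $\vartheta$ as in (\ref{family.lem}). The fibers of $f$ have complex dimension $4k$. After shrinking $\Delta$, we may assume that all the sheaves $R^if_*\vartheta$ are locally free outside $0$. Let $C\subset\Delta$ be a small circle around $0$ and set $M:=f^{-1}(C)$.

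The line bundle $\vartheta$ gives a spin structure on the fibers. Together with the spin structure of $\Delta$, it gives one on $\mathcal X\setminus\{x'\}$. Remove a small ball around $x'$ from the preimage of the disc bounded by $C$. The result is a spin cobordism between $M$ and $L$, and the spin structure of $L$ is unique. Hence $\alpha(L)=\alpha(M)$.

The fibers of $M\to C$ are spin manifolds of real dimension $8k$. Their real Dirac operators have an index
$$
\ind\in KO(C)\cong\z\oplus\z/2.
$$
By the index theorem for real families \cite{as5}, $\alpha(M)$ is the push forward of $\ind$ to a point. The circle $C$ has its bounding spin structure. So the trivial line bundle pushes forward to $0$ and the M\"obius bundle to $1$. Therefore
$$
\alpha(M)=w_1(\ind).
$$

We compute $\ind$ using K\"ahler metrics on the fibers $\mathcal X_t$. The complex harmonic spinors on $\mathcal X_t$ are $\sum_iH^i(\mathcal X_t,\vartheta)$, and these spaces form vector bundles $E^i$ over $C$. The real structure is given by the conjugate linear Hodge star, which maps $E^i$ to $E^{4k-i}$ and induces Serre duality; see \cite{atiyah, hitchin}.

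For $i<2k$, the real part of $E^i\oplus E^{4k-i}$ is isomorphic to the complex bundle $E^i$, so it is orientable. On $E^{2k}$, Serre duality is a nondegenerate symmetric form $Q$. A constant multiple of $Q$ is positive definite on the real part of $E^{2k}$. Thus $w_1(\ind)=0$ provided that $(E^{2k},Q)$ extends to a vector bundle with a nondegenerate symmetric form over the disc. Indeed, such an extension is trivial as a bundle with structure group $O(r,\c)$, and $O(r,\c)$ retracts to $O(r)$.

This is where the Cohen--Macaulay assumption is used. The morphism $f$ is flat and Gorenstein, so relative duality and (\ref{family.lem}.3) give an isomorphism
$$
Rf_*\vartheta\cong R\mathcal Hom(Rf_*\vartheta,\o_\Delta)[-4k]
$$
over the whole disc. Since $\Delta$ is a smooth curve, in degree $2k$ this gives an exact sequence
$$
0\to\mathcal Ext^1(R^{2k+1}f_*\vartheta,\o_\Delta)\to R^{2k}f_*\vartheta\to\mathcal Hom(R^{2k}f_*\vartheta,\o_\Delta)\to0.
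$$
The first term is torsion and the last one is locally free. So $Q$ extends to a perfect pairing on the vector bundle $R^{2k}f_*\vartheta/(\mbox{torsion})$, as required.

Finally, rational singularities are Cohen--Macaulay.\qed
\end{say}

\medskip
Every compact Sasakian manifold of dimension at least $5$ is diffeomorphic to the link of a normal weighted homogeneous singularity \cite{bg-book}. By (\ref{real.thm}), (\ref{cm.thm}) and (\ref{seifert.rem}), if a Hitchin sphere is Sasakian, then this singularity is not Cohen--Macaulay, and its Seifert $G_m$-bundle cannot be deformed to one defined over $\r$. Whether such bundles exist remains open.

\end{document}
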